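\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmN}{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\XX}{\mathfrak X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\kk}{\boldsymbol k}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}

\title{Admissible distributions on Galois deformation spaces}
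\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We extend the theorems of Amice--V\'elu and Vishik from characters to Galois representations of any dimension. On the space of all deformations of an $n$-dimensional mod $p$ Galois representation of a $p$-adic field, with $p\nmid 2n$, we show that a function of logarithmic order $h$ is the same thing as an admissible system of values at the de Rham points with regular Hodge--Tate weights in $[d,e]$, provided that $h<e-d+2-n$. This bound is sharp. The same holds on universal deformation spaces of modular forms. As an application, we show that the critical Rankin--Selberg values of an eigenform of weight $k$ and slope $\alpha<(k-2)/2$ are interpolated by a unique function of order $2\alpha$ on such a space.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

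Throughout, $p$ is an odd prime, and embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_p$ are fixed. We write $\ord$ for the valuation with $\ord(p)=1$. The coefficient field $\K$ is a sufficiently large finite extension of $\Q_p$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\FF$.

The $p$-adic $L$-function of a non-ordinary motive is unbounded, so it is not determined by the mere density of the critical points. To work with such a function over a deformation ring, one has to know in which space it lies, how to build an element of that space, and which values determine it. For cyclotomic twists the answers are classical \cite{AV,Vi}. Let $\HH_h$ be the space of series $\sum c_iX^i\in\K[[X]]$ with $|c_i|=O(i^h)$, and put $\Omega_m=\prod_{i=d}^e((1+X)^{p^m}-(1+p)^{ip^m})$. Suppose that $h<e-d+1$.

\begin{thmN}\label{cl1}
An element of $\HH_h$ which vanishes at the roots of every $\Omega_m$ is zero.
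\end{thmN}

\begin{thmN}\label{cl2}
A compatible system of elements $s_m\in\K[X]/(\Omega_m)$ of size $O(p^{hm})$ comes from an element of $\HH_h$.
\end{thmN}

Fukunaga and Ochiai \cite{FO} raised the problem of finding such a theory for general Galois deformations. They solved it for finite free extensions of multi-variable Iwasawa algebras, taking as arithmetic points all the points above arithmetic characters. This is the situation of nearly ordinary families. A universal deformation space in rank $n\ge2$ is different. Its de Rham points are not given as the fibres of a map to a space of characters, their codimension exceeds the number of Hodge--Tate weights, and there is no explicit substitute for $\Omega_m$. The purpose of this article is to establish the theory on these spaces.

We treat the following two cases.
\begin{itemize}
\item[(L)] $F/\Q_p$ is any finite extension, $p\nmid2n$, and $R$ is the framed deformation ring of any continuous $\bar\rho:G_F\to\GL_n(\FF)$.
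\item[(G)] $F=\Q_p$, $n=2$, $p\ge5$, and $R$ is the universal deformation ring of an odd $\bar\rho:G_{\Q,\{p\}}\to\GL_2(\FF)$. We assume that $\bar\rho$ is absolutely irreducible over $\Q(\mu_p)$. If its semisimplification at $p$ is $\chi_1\oplus\chi_2$ over $\overline\FF$, we assume $\chi_1/\chi_2\ne1,\bar\varepsilon^{\pm1}$.
\end{itemize}
Here $\varepsilon$ is the cyclotomic character, of Hodge--Tate weight $1$. In both cases $R$ is a reduced $\OO$-flat complete intersection (\cite{BIP}, \cite[Theorem 3.2]{Lo}). It is therefore finite free over a subring $A=\OO[[X_1,\dots,X_t]]$, which we fix.

Let $\XX$ be the rigid generic fibre of $R$, and $\rho_x$ the representation at $x\in\XX(\overline\Q_p)$. Let $\XX_m$ be the affinoid where all $\ord X_i\ge p^{-m}$. Let $B_m$ be its ring of functions, with its Gauss valuation $v_m$ (see \S\ref{prep}). For $h\ge0$ put
\[
\HH_h(R)=\bigl\{f\in\OO(\XX)\ \big|\ \inf_m\,(v_m(f)+hm)>-\infty\bigr\}.
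\]
This space does not depend on $A$. Indeed, by Lemma \ref{sup} the condition says that $|f(x)|=O(\operatorname{dist}(x)^{-h})$, where $\operatorname{dist}(x)=\min_{r\in\mm_R}\ord r(x)$.

A \emph{regular weight} $\kk$ consists of integers $k_{\sigma,1}>\dots>k_{\sigma,n}$ for each embedding $\sigma:F\to\K$. Put $K(m)=1+p^mM_n(\OO_F)$ for $m\ge1$. In case (L), let $Z_m^{\kk}$ be the set of $x$ such that $\rho_x$ is de Rham of weight $\kk$ and the smooth representation of $\GL_n(F)$ attached to its Weil--Deligne representation has a non-zero $K(m)$-fixed vector. In case (G), we require in addition that $\rho_x\simeq\rho_g\otimes\varepsilon^j$ for a newform $g$ and $j\in\Z$.

Fix integers $d,e$ such that
\[
N:=e-d+2-n\ \ge\ 1 .
\]
Let $Z_m$ be the union of the $Z_m^{\kk}$ over the regular weights with entries in $[d,e]$, and let $I_m\subset R$ be its ideal. We define
\[
J_h^{[d,e]}(R)=\Bigl\{(s_m)\in\varprojlim_m B_m/I_mB_m\ \Big|\ \inf_m\,(v_m(\tilde s_m)+hm)>-\infty\text{ for some lifts }\tilde s_m\Bigr\}.
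\]
It receives in particular every compatible system $s_m\in(R/I_m)[1/p]$ with denominators $O(p^{hm})$. The following results correspond to Theorems \ref{cl1} and \ref{cl2}.

\begin{thmA}\label{A}
If $h<N$, an element of $\HH_h(R)$ which vanishes on $\bigcup_mZ_m$ is zero. There is a non-zero element of $\HH_N(R)$ which vanishes on $\bigcup_mZ_m$.
\end{thmA}

\begin{thmA}\label{B}
If $h<N$, restriction is an isomorphism $\HH_h(R)\xrightarrow{\sim}J_h^{[d,e]}(R)$.
\end{thmA}

Both come from a Schwarz lemma, which replaces division by $\Omega_m$.

\begin{thmA}\label{C}
There is a constant $C$ such that, for all $0\le j\le m$ with $m\ge1$ and all $f\in B_m$ vanishing on $Z_m\cap\XX_m$,
\[
v_j(f)\ge v_m(f)+N(m-j)-C .
\]
\end{thmA}

The space $\HH_h(R)$ also has a description by distributions. Let $M$ be the patched module of \cite{CEG} in case (L), and the completed homology of modular curves in case (G). It is finite free over the Iwasawa algebra $\Lambda$ of a compact $p$-adic Lie group, and $\OO(\XX)$ acts by matrices of locally analytic distributions on that group.

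\begin{thmA}\label{D}
A function $f\in\OO(\XX)$ lies in $\HH_h(R)$ if and only if it acts on $M$ by a matrix of distributions of order $h$.
\end{thmA}

\begin{rem}
We compare these statements with earlier work.
\begin{enumerate}
\item For $h=0$, the first part of Theorem \ref{A} says that de Rham points of fixed weight are dense in $\operatorname{Spec}R$. In case (L) this is known, even for smaller sets of points, by work of Hellmann--Schraen \cite{HS}, Emerton--Pa\v sk\=unas \cite{EP} and B\"ockle--Iyengar--Pa\v sk\=unas \cite{BIP}. Such points are not Zariski dense in $\XX$. Theorem \ref{A} locates the exact order of growth at which density fails. Our \S\ref{group} is a quantitative form of the ``capture'' method of \cite{EP}.
\item That Hecke operators act analytically on locally analytic vectors was observed by Pan \cite{Pa}. The easier half of Theorem \ref{D} is a quantitative version of this.
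\item The other half uses the flatness of $M$ over $A$. Gee and Newton \cite{GN} reduced flatness to a bound on a Gelfand--Kirillov dimension; for $\GL_2$ see \cite{BHHMS,So,ZH}. We prove the bound that we need in \S\ref{flat}. The method of reducing Casimir elements modulo $p$ is due to Sorgdrager \cite{So}, who used it for Banach representations of $\GL_2$. We can apply it in families because the Sen polynomial has logarithmic growth (\S\ref{sen}).
\end{enumerate}
\end{rem}

We now state the application, in case (G). Let $\ff\in S_k(p^{m(\ff)},\psi)$ be a normalized eigenform, with $m(\ff)\ge1$ minimal and with $U_p$-eigenvalue $a_p$ of valuation $\alpha$. For $g\in S_l(p^\beta,\xi)$ and $\beta\ge m(\ff)$ put
\[
\Lambda_{p^\beta}(s,\ff,g)=\Gamma_{\mathbb C}(s-l+1)\Gamma_{\mathbb C}(s)\,L^{(p)}(2s+2-k-l,\psi\xi)\sum_{u\ge1}a_u(\ff)a_u(g)u^{-s}.
\]
Here $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$, and $L^{(p)}$ omits the Euler factor at $p$. We write $\tau_{p^\beta}=\left(\begin{smallmatrix}0&-1\\p^\beta&0\end{smallmatrix}\right)$ and $g^{[p]}=\sum_{p\nmid u}a_u(g)q^u$, and $g^\rho$ is the form with conjugate coefficients. Slash operators and Petersson products are normalized as in \cite[\S6.1]{FO}. Put
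\[
\Omega_{\ff}=2^{k+1}\sqrt{-1}^{\,-k}(p^{k/2-1}/a_p)^{m(\ff)}\,\langle\ff^\rho|_k\tau_{p^{m(\ff)}},\ff\rangle .
\]

\begin{thmA}\label{E}
Assume $2\alpha<k-2$. There is a unique $L_{\ff}\in\HH_{2\alpha}(R)$ such that
\begin{equation}\label{interp}
L_{\ff}(x)=\sqrt{-1}^{\,2j+l}\Bigl(\frac{p^{j+l/2}}{a_p}\Bigr)^{\beta}\,
\frac{\Lambda_{p^\beta}(j+l,\ff,g^{[p]}|_l\tau_{p^\beta})}{\Omega_{\ff}}
\end{equation}
whenever $\rho_x\simeq\rho_g\otimes\varepsilon^j$ for a newform $g$ of weight $l\ge2$ and $0\le j<k-l$. Here $\beta\ge m(\ff)$ is any integer such that $g^{[p]}$ has level $p^\beta$.
\end{thmA}

\begin{rem}
\begin{enumerate}
\item There is no condition on $g$ at $p$. If $g$ is supercuspidal at $p$, of conductor $p^b$, and $g|_l\tau_{p^b}=w(g)g^\rho$, then \eqref{interp} reads
\[
L_{\ff}(x)=\sqrt{-1}^{\,2j+l}\,w(g)\,(p^{j+l/2}/a_p)^{b}\,\Lambda_{p^\beta}(j+l,\ff,g^\rho)/\Omega_{\ff}.
\]
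\item For ordinary $\ff$ this function is due to Loeffler \cite{Lo}; see also \cite{HL}. A conditional approach to finite slope is given by Gu \cite{Gu}. For pairs of Coleman families see \cite{Ur,AI}. What the present theory supplies is the order of growth and the characterization by the critical values of the single form $\ff$. By Theorem \ref{A}, no such characterization in $\HH_{2\alpha}(R)$ holds when $2\alpha\ge k-2$.
\item In \cite{FO}, $g$ runs through a Hida family and $k>\lfloor2\alpha\rfloor+\lfloor\alpha\rfloor+2$ is assumed. It is asked there whether this can be relaxed. For a family whose residual representation satisfies (G), pulling back $L_{\ff}$ gives a two-variable function interpolating the same critical values as soon as $k>\lfloor2\alpha\rfloor+2$.
\end{enumerate}
\end{rem}

\section{Preparation on the notation}\label{prep}

The letter $C$ denotes a constant which may change from line to line. It never depends on the indices $m$ and $j$.

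\subsection{Functions on the deformation space}
Fix a basis $(r_i)$ of $R$ over $A$. For $s>0$ put
\[
v^{(s)}\Bigl(\sum c_{\gamma,i}X^\gamma r_i\Bigr)=\inf\,(\ord c_{\gamma,i}+s|\gamma|),\qquad v_m=v^{(p^{-m})}.
\]
Then $B_m$ is the completion of $R[1/p]$ for $v_m$. We have $v_m(fg)\ge v_m(f)+v_m(g)$, with equality if $f\in A$, and $v_j\ge v_m$ for $j\le m$.

The sets $Z_m^{\kk}$ are Zariski closed in $\operatorname{Spec}R[1/p]$. In case (G) they are finite. In case (L), the existence of a $K(m)$-fixed vector depends only on the inertial type and allows finitely many types, so the claim follows from \cite{Ki}. Let $I_m^{\kk}\subset R$ be the ideal of $Z_m^{\kk}$.

\begin{lem}\label{sup}
Let $f\in B_m$.
\begin{enumerate}
\item $v_m(f)\le\inf_{x\in\XX_m}\ord f(x)\le v_m(f)+C$, with $C$ independent of $f$.
\item If $f$ vanishes on $Z\cap\XX_m$, where $Z$ is Zariski closed with ideal $I\subset R$, then $f\in IB_m$.
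\end{enumerate}
\end{lem}
\begin{proof}
(1) The first inequality is clear. The discriminant $\Delta\in A$ of $(r_i)$ is non-zero since $R$ is reduced. If $f=\sum f_ir_i$, then $\Delta f_i=\operatorname{Tr}(fr_i')$ for fixed $r_i'\in R$. A value of this trace is a sum of values of $fr_i'$ on $\XX_m$. Hence $v_m(f_i)\ge\inf_x\ord f(x)-v_0(\Delta)$.

(2) The ring $R/I$ is reduced and excellent, so its generic fibre is reduced by \cite[Lemma 7.1.9]{dJ}. Apply the Nullstellensatz to $B_m/IB_m$.
\end{proof}

\subsection{A compact open subgroup}\label{H}
Put $D=n^2[F:\Q_p]$ and $\delta=\frac12n(n-1)[F:\Q_p]$. Let $\pi$ be a uniformizer of $F$ and $e_F$ its ramification index. Let $(\xi_a)$ in $\OO_F$ lift an $\FF_p$-basis of the residue field. Let $(\theta_{i,a})$, $0\le i<e_F$, be the basis of $F/\Q_p$ which is trace dual to $(\pi^{-i}\xi_a)$.

Choose an increasing and strictly convex sequence of integers $\omega_j\ge2$ $(j\ge0)$ with $\omega_{j+e_F}=p\omega_j$. One is obtained by rounding a large multiple of $p^{j/e_F}$ for $0\le j<e_F$. For $c$ large, the $D$ elements
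\[
g_\nu=\exp(p^c\theta_{i,a}E_{uv}),\qquad\nu=(i,a,u,v),
\]
form an ordered basis of a uniform open subgroup $H\subset\GL_n(\OO_F)$. Put $\omega_\nu=\omega_i$. For $c$ large, $\omega(\prod g_\nu^{x_\nu})=\min(\omega_\nu+\ord x_\nu)$ is a $p$-valuation with $\omega([g,g'])>\omega(g)+\omega(g')$ for $g,g'\neq1$. We identify $H$ with $\Z_p^D$ by the coordinates $x_\nu$. The cosets of $H_m=H^{p^m}$ then correspond to those of $p^m\Z_p^D$.

Let $Y=(Y_1,\dots,Y_q)$ be variables, $\Lambda=\OO[[Y]][[H]]$ and $b_\nu=g_\nu-1$. For $0<s\le1$ put
\[
w^{(s)}\Bigl(\sum c_{\gamma,\beta}Y^\gamma b^\beta\Bigr)=\inf\Bigl(\ord c_{\gamma,\beta}+s|\gamma|+s\sum_\nu\omega_\nu\beta_\nu\Bigr),\qquad w_m=w^{(p^{-m})}.
\]
These define ring filtrations \cite[\S4]{ST}. By the strict inequality for commutators, the graded ring of $\Lambda$ is the commutative polynomial ring $\FF[\varpi,Y,b]$. The image of an element in the graded ring is called its \emph{symbol}. A distribution $\mu$ has \emph{order $h$} if $w_m(\mu)+hm$ is bounded below.

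\subsection{The module $M$}
Let $V_{\kk}$ be the algebraic representation of $\operatorname{Res}_{F/\Q_p}\GL_n$ of highest weight $(k_{\sigma,i}+i+i_0)_{\sigma,i}$. The integer $i_0$ depends only on normalizations.

\begin{pro}\label{M}
For suitable $q$ and $i_0$ there are a finite free $\Lambda$-module $M$, a complete local noetherian $\OO[[Y]]$-algebra $R'$ with residue field $\FF$ acting $\Lambda$-linearly on $M$, and a flat local map $R\to R'$, with the following properties.
\begin{enumerate}
\item $R$ acts faithfully on $M$, and $\dim R'=1+q+D-\delta$.
\item If $K(m)\subset H$, every continuous $K(m)$-equivariant $\OO$-linear map $M\to V_{\kk}$ vanishes on $I_m^{\kk}M$.
\end{enumerate}
\end{pro}
\begin{proof}
These are known results. In case (L), take $M=M_\infty$, $R'=R_\infty$ and $\OO[[Y]]=S_\infty$ from \cite[\S2]{CEG}. By \cite[\S6]{BIP}, the construction applies to every $\bar\rho$ when $p\nmid2n$, and $R$ acts faithfully. The module is finite projective over $S_\infty[[\GL_n(\OO_F)]]$ \cite[Proposition 2.10]{CEG}. By construction $R_\infty$ is the completed tensor product of $R$ with an $\OO$-flat algebra, and $\dim R_\infty=\dim S_\infty+\frac12n(n+1)[F:\Q_p]$.

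A map as in (2) factors through the module patched from spaces of classical automorphic forms of weight $\kk$ and level $K(m)$ at the distinguished place. The Hecke algebras of these spaces are reduced and $\OO$-flat. By local--global compatibility their Galois representations, with any framing, give points of $Z_m^{\kk}$. So $I_m^{\kk}$ kills these framed spaces, and hence their patched limit. This is the argument of \cite[Lemmas 4.17 and 4.18]{CEG}, where it is written for a single smooth type.

In case (G), take $q=0$, $R'=R$, and let $M$ be the completed $H_1$ of the modular curves of tame level $1$, localized at $\bar\rho$. It is free over $\OO[[H]]$, because the curves have the homotopy type of graphs and the localized $H_0$ vanishes. Its Hecke algebra is $R$, of dimension $4$, by results of B\"ockle and Emerton (\cite[Theorem 1.2.3]{Em11}, \cite[Theorem 3.2]{Lo}). The maps in (2) form the localized $H^1$ of level $K(m)$ with coefficients in $V_{\kk}$ \cite{Em06}. So (2) is the Eichler--Shimura isomorphism, once we compose the action of $\GL_2(\Z_p)$ with the inverse transpose if the normalization requires it.
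\end{proof}

Fix a basis $\ee_1,\dots,\ee_r$ of $M$. We extend $w^{(s)}$ to $M[1/p]$ as the minimum over the coordinates, and write $M_m$ for the completion for $w_m$.

\section{Distributions on a compact open subgroup of $\GL_n(F)$}\label{group}

Fix $c_0$ with $p^{c_0-1}\ge\max_\nu\omega_\nu$. Let $LA_m$ be the space of functions on $\Z_p^D$ which are analytic on every coset of $p^m\Z_p^D$, with its Gauss valuation. By Amice's theorem \cite{Am}, the functions $\binom x\beta\prod_\nu\lfloor\beta_\nu/p^m\rfloor!$ form an orthonormal basis of $LA_m$. We have $\ord(\lfloor\beta_\nu/p^m\rfloor!)\ge\beta_\nu p^{-m-1}-1$. Hence an element $\mu=\sum\mu_\beta b^\beta$ of the $w_{m+c_0}$-completion of $\OO[[H]][1/p]$ is a functional on $LA_m$, with $\mu(\binom x\beta)=\mu_\beta$ and
\begin{equation}\label{amice}
\ord\mu(\phi)\ge w_{m+c_0}(\mu)+v_{LA_m}(\phi)-D .
\end{equation}

\begin{lem}\label{schwarzH}
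Suppose that $\mu$ kills $1_{H_mg}\,\phi$ for every $g\in H$ and every matrix coefficient $\phi$ of every $V_{\kk}$ with entries of $\kk$ in $[d,e]$. Then, with $C$ independent of $\mu$,
\[
w_j(\mu)\ge w_{m+c_0}(\mu)+N(m-j)-C\qquad(0\le j\le m).
\]
\end{lem}
\begin{proof}
Up to twist by one algebraic character $\chi$, the $V_{\kk}$ in question are all those whose highest weight has entries in $[0,N-1]$. By Cauchy's decomposition of polynomials on matrices, their matrix coefficients span a space containing $\chi P$ for every polynomial $P$ of degree $<N$ in the $D$ entries $\sigma(g_{uv})$.

These entries are local coordinates at every $y\in H$. So for $|\gamma|<N$ there is a unique function $\phi_{y,\gamma}=\chi P$ of this kind with
\[
\phi_{y,\gamma}(x)=(x-y)^\gamma+(\text{terms of degree}\ge N\text{ in }x-y).
\]
By compactness of $H$, the $\phi_{y,\gamma}$ are bounded in $LA_0$. On $y+p^m\Z_p^D$ the error term therefore has Gauss valuation at least $Nm-C$.

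Let $l$ be the least integer $\ge0$ with $p^l>|\beta|$, and suppose first that $l\le m$. Then $\binom x\beta$ has valuation $0$ in $LA_l$, so
\[
\binom x\beta=\sum_\gamma c_\gamma p^{-l|\gamma|}(x-y)^\gamma\qquad\text{with }\ord c_\gamma\ge0 .
\]
On $y+p^m\Z_p^D$ this differs from $\sum_{|\gamma|<N}c_\gamma p^{-l|\gamma|}\phi_{y,\gamma}$ by a function of Gauss valuation at least $N(m-l)-C$. We do this on every coset. The hypothesis and \eqref{amice} give
\[
\ord\mu_\beta\ge w_{m+c_0}(\mu)+N(m-l)-C .
\]
Since $p^{-j}|\beta|\ge p^{l-j-1}-1\ge N(l-j)-C$, the term $\mu_\beta b^\beta$ satisfies the required bound. If instead $|\beta|\ge p^m$, then $w_j(b^\beta)-w_{m+c_0}(b^\beta)\ge p^{m-j}\ge N(m-j)-C$, which again suffices.
\end{proof}

Write $y\in M_{m+c_0}$ as $\sum Y^\gamma\mu_{\gamma,i}\ee_i$. A \emph{test map of weight $\kk$ and level $m$} is a map
\[
y\longmapsto\int_{H_mg}g'\mathbf v\ d\mu_{\gamma,i}(g')\in V_{\kk},
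\]
for fixed $\gamma$, $i$, $g\in H$ and $\mathbf v\in V_{\kk}$. It is continuous on $M$ and on $M_{m+c_0}$, and it commutes with $H_m$ and with the Lie algebra. Fix $c_1\ge1$ with $K(m+c_1)\subset H_m$ for all $m$. Proposition \ref{M} and Lemma \ref{schwarzH} give the following.

\begin{cor}\label{test}
\begin{enumerate}
\item Test maps of weight $\kk$ and level $m$ kill $I^{\kk}_{m+c_1}M_{m+c_0}$.
\item If $y\in M_{m+c_0}$ is killed by all test maps of level $m$ with weights in $[d,e]$, then $w_j(y)\ge w_{m+c_0}(y)+N(m-j)-C$ for $0\le j\le m$.
\end{enumerate}
\end{cor}

\begin{lem}\label{easy}
There is $c_2$ such that the action of $R$ extends to an action of $B_{m+c_2}$ on $M_m$, with $w_m(fy)\ge v_{m+c_2}(f)+w_m(y)-1$.
\end{lem}
\begin{proof}
No $\Lambda$-endomorphism of $M$ lowers $w_m$. Since $M/\mm_\Lambda M$ is finite, $\mm_R^aM\subset\mm_\Lambda M$ for some $a$. So an element of $\mm_R^a$ raises $w_m$ by at least $p^{-m}\ord\varpi$. Thus $X^\gamma$ raises it by at least $\lfloor|\gamma|/a\rfloor p^{-m}\ord\varpi$. Take $p^{-c_2}\le\ord(\varpi)/a$.
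\end{proof}

\section{Growth of the Sen polynomial}\label{sen}

For each $\sigma$ there is a Sen polynomial $P_\sigma(T)=\sum_{i=0}^n(-1)^ia_{\sigma,i}T^{n-i}$ over $\OO(\XX)$, whose roots at $x$ are the $\sigma$-labelled Sen weights of $\rho_x|_{G_F}$ \cite[\S4.1]{BC}.

\begin{pro}\label{growth}
We have $a_{\sigma,i}\in\HH_i(R)$.
\end{pro}
\begin{proof}
By Lemma \ref{sup}, it suffices to show that all Sen weights at points of $\XX_m$ have valuation $\ge-m-C$. We run Sen's method with constants which shrink along the cyclotomic tower. Say that an operator $T$ \emph{loses at most} $\epsilon$ if $\ord(Ty)\ge\ord(y)-\epsilon$ for all $y$.

\smallskip\noindent\textbf{Step 1.}
Let $F'/F$ be a finite extension trivializing $\bar\rho$, and put $F_j=F'(\mu_{p^j})$. For large $j$, the extension $F_{j+1}/F_j$ is totally ramified of degree $p$, its different has valuation $1+O(p^{-j})$, and the normalized trace $\mathrm t_j:\widehat F_\infty\to F_j$ loses $O(p^{-j})$ \cite[\S3.1]{Ta}.

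Let $i_j$ be the ramification break of $F_{j+1}/F_j$, and $e(\cdot)$ the absolute ramification index. The estimate for the different gives $i_j/e(F_{j+1})\to1/(p-1)$. Fix a large $l$ with $i_l/e(F_{l+1})>1/(p(p-1))$, and a generator $\gamma$ of $\Gal(F_\infty/F_l)$. For $j>l$ the lower break of $\gamma$ on $F_j$ is $i_l$. Hence
\begin{equation}\label{gain}
\ord(\gamma y-y)\ge\ord y+\frac{i_l}{e(F_j)}>\ord y+\frac{p^{l-j}}{p-1}\qquad(y\in F_j^\times).
\end{equation}
If $\zeta$ is a primitive $p^{j+1}$-th root of unity, then $\ord(\gamma(\zeta)/\zeta-1)=p^{l-j}/(p-1)$. So $\gamma-1$ raises the valuation on $\zeta F_j$ by exactly this amount.

The kernel of $\mathrm t_j$ is the completed sum of the $\gamma$-stable spaces $\zeta_{j'+1}^aF_{j'}$, for $j'\ge j$ and $0<a<p$, where $\zeta_{j'+1}$ has order $p^{j'+1}$. The projections $y\mapsto\zeta_{j'+1}^a\mathrm t_{j'}(\zeta_{j'+1}^{-a}y)$ lose $O(p^{-j'})$. Therefore $\gamma-1$ is invertible on $\ker\mathrm t_j$, and both $\mathrm t_j$ and this inverse lose at most $\epsilon_j=Cp^{-j}$.

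\smallskip\noindent\textbf{Step 2.}
Let $x\in\XX_m$ be defined over $E$. Give $E\otimes_{\Q_p}\mathbb C_p$ the tensor product valuation. Since $E$ has an orthogonal basis over $\Q_p$, the estimates of Step 1 persist.

On $G_{F'}$ we have $\ord(\rho_x-1)\ge2\eta$ with $\eta=p^{-m}/C$. Apply almost \'etale descent \cite[Corollaire 3.2.2]{BC}, in which the loss is arbitrarily small. It gives a basis of $\rho_x\otimes_{\Q_p}\mathbb C_p$ fixed by $G_{F_\infty}$, in which $\gamma$ has a matrix $U$ over $E\otimes\widehat F_\infty$ with $\ord(U-1)\ge\eta$.

Choose $j=m+O(1)$ with $j>l$ and $5\epsilon_j\le\eta$. Write $U=1+U_1+U_2$, with $U_1$ over $E\otimes F_j$ and $\mathrm t_jU_2=0$. Then $\ord U_1\ge4\epsilon_j$ and $\ord U_2\ge b$ for some $b\ge4\epsilon_j$. With $V=(1-\gamma)^{-1}U_2$ we have
\[
(1+V)^{-1}U\gamma(1+V)=1+U_1+(\text{terms of valuation}\ge b+3\epsilon_j).
\]
This change of basis replaces $b$ by $b+2\epsilon_j$ and keeps the bound on $U_1$. Iterating, we may assume $U_2=0$.

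The $E\otimes F_j$-span of the basis is now Sen's module. By \eqref{gain}, the operator $\gamma-1$ raises valuations on it by at least $p^{-m}/C$. Hence the Sen operator $\log\gamma/\log\varepsilon(\gamma)$ loses at most
\[
C+\max_{u\ge1}\,(\ord u-up^{-m}/C)\le m+C .
\]
This bounds its eigenvalues as required.
\end{proof}

\begin{cor}\label{sharp}
There is a non-zero element of $\HH_N(R)$ which vanishes on $\bigcup_mZ_m$.
\end{cor}
\begin{proof}
Let $Q(T)=\prod_{i=d}^e(T-i)$. The divided difference $Q[T_1,\dots,T_n]$ is a symmetric polynomial of degree $N$, and it vanishes at any $n$ distinct roots of $Q$. Evaluate it at the roots of one $P_\sigma$. By Proposition \ref{growth} we get an element of $\HH_N(R)$ which vanishes on every $Z_m$. Its value at $\rho_x\otimes\varepsilon^{(p-1)u}$ is a polynomial in $u\in\Z$ with leading term $\binom{N+n-1}{n-1}((p-1)u)^N$. So it is not zero.
\end{proof}

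\section{Flatness of the module $M$}\label{flat}

Let $E^\sigma=(E^\sigma_{uv})$ be the matrix formed by the standard basis of the $\sigma$-factor of $\mathfrak{gl}_n(F)\otimes_{\Q_p}\K$. Write $\mathrm c_i$ for the sum of the principal $i\times i$ minors of a matrix. By the Harish-Chandra isomorphism there is a central element
\[
z_{\sigma,i}=\mathrm c_i(E^\sigma)+(\text{terms of degree}<i\text{ in the }E^\sigma_{uv})
\]
of the enveloping algebra which acts on every $V_{\kk}$ by the $i$-th elementary symmetric function of $k_{\sigma,1},\dots,k_{\sigma,n}$. The next lemma is a case of the results of \cite{DPS}. We include the short proof available here.

\begin{lem}\label{casimir}
For each basis vector $\ee$ of $M$ we have $z_{\sigma,i}\ee=a_{\sigma,i}\ee$ in every $M_m$.
\end{lem}
\begin{proof}
Let $y$ be the difference. We have $w_m(\log g_\nu)\ge-m-C$. Together with Lemma \ref{easy} and Proposition \ref{growth}, this gives $w_m(y)\ge-im-C$. On $Z^{\kk}_m$ the function $a_{\sigma,i}$ is constant, equal to the eigenvalue of $z_{\sigma,i}$ on $V_{\kk}$. By Lemma \ref{sup}(2) and Corollary \ref{test}(1), all test maps of all weights kill $y$. Apply Corollary \ref{test}(2) with an interval for which $N>n$, and let $m\to\infty$.
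\end{proof}

The following lemma is modelled on Laumon's theorem that the global nilpotent cone is isotropic \cite{La}. Let $\kappa$ be a finitely generated field over $\FF$, and $\mathcal D$ the $\kappa$-space of its derivations. For a nilpotent $y\in M_n(\kappa)$ put $T_y=[M_n(\kappa),y]$ and $o(y)=\dim T_y\le n(n-1)$.

\begin{lem}\label{pencil}
Let $y,y'\in M_n(\kappa)$, and suppose that $y+\lambda y'$ is nilpotent for an indeterminate $\lambda$. Then
\[
\dim_\kappa\{\partial y\mid\partial\in\mathcal D,\ \partial y'=0\}\le\tfrac12\bigl(n(n-1)+o(y)-o(y')\bigr).
\]
\end{lem}
\begin{proof}
For nilpotent $y$, choose $g$ with $g^{-1}yg$ strictly upper triangular, and put $\vartheta_y=\tr(y\,dg\,g^{-1})\in\Omega^1_\kappa$. This form is unchanged when $g$ is multiplied on the right by an upper triangular matrix or by a constant matrix. By the Bruhat decomposition it does not depend on $g$.

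We claim that $\vartheta_{y+y'}=\vartheta_y+\vartheta_{y'}$. View $\Theta=\lambda_0y+\lambda_1y'$ as a map $\OO^n\to\OO(1)^n$ on $\mathbb P^1_\kappa$. A full flag on which $\Theta$ is strictly triangular exists at the generic point, and it extends to a flag of subbundles. Extend $d$ by $d\lambda_0=d\lambda_1=0$. For a local frame $g$ adapted to the flag, $\tr(\Theta\,dg\,g^{-1})$ does not depend on the frame. It is thus a global section of $\OO(1)\otimes\Omega^1_\kappa$, that is, a linear form in $(\lambda_0,\lambda_1)$. Evaluation at $(1,0)$, $(0,1)$ and $(1,1)$ proves the claim.

The space $T_y$ carries the non-degenerate alternating form $\langle[X,y],\xi\rangle_y=\tr(X\xi)$. Write $y=gy_0g^{-1}$ with $y_0$ in Jordan form. Then $\partial y=[\partial g\,g^{-1},y]\in T_y$, and $d\vartheta_y(\partial,\partial')=-\langle\partial y,\partial'y\rangle_y$. Give $T_y\oplus T_{y'}\oplus T_{y+y'}$ the form
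\[
\langle\ ,\ \rangle_y+\langle\ ,\ \rangle_{y'}-\langle\ ,\ \rangle_{y+y'}.
\]
By the claim, the vectors $(\partial y,\partial y',\partial y+\partial y')$ are mutually orthogonal. The vectors $([X,y],[X,y'],[X,y+y'])$ are orthogonal to every vector of the shape $(\xi,\xi',\xi+\xi')$. So the two families span an isotropic subspace.

This subspace surjects onto $T_{y'}$, and the kernel contains $(\partial y,0,\partial y)$ whenever $\partial y'=0$. Its dimension is at most $\frac12(o(y)+o(y')+o(y+y'))$. The lemma follows.
\end{proof}

\begin{pro}\label{GK}
The $\FF[[H]]$-module $\overline M=M/(\varpi,X,Y)M$ has dimension at most $\delta$.
\end{pro}
\begin{proof}
\textbf{Step 1.}
Put $\Lambda'=\Lambda[[X]]$ and write $M=\Lambda'^{\,r}/\mathcal R$, using the basis $(\ee_i)$. Extend $w^{(s)}$ to $\Lambda'$ by giving each $X_i$ the value $p^as$, where $a$ will be chosen below.

Let $u^{(s)}$ be the quotient semivaluation on $M[1/p]$. Then $u^{(s)}\ge w^{(s)}$, no element of $R$ lowers $u^{(s)}$, and each $X_i$ raises it by at least $p^as$. Pass to the completion for $u^{(s)}$. For $p^as\le1$, Lemma \ref{casimir} and Proposition \ref{growth} give
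\begin{equation}\label{small}
u^{(s)}(z_{\sigma,i}\ee)\ge v^{(p^as)}(a_{\sigma,i})\ge i(\log_ps+a)-C,
\end{equation}
with $C$ independent of $a$ and $s$. Here $\log_p$ is the real logarithm to base $p$.

\smallskip\noindent\textbf{Step 2.}
We compute the symbol of $z_{\sigma,i}$. By the choice of the basis $\theta$ in \S\ref{H},
\[
E^\sigma_{uv}=p^{-c}\sum_{i',a'}\sigma(\pi^{-i'}\xi_{a'})\log(1+b_{i',a',u,v}).
\]
Only powers $b^{p^\mu}$ can contribute to the symbol. For $j=i'+\mu e_F$ with $0\le i'<e_F$, define
\[
y_{\sigma,j}=\Bigl(\sum_{a'}\overline{\sigma(\xi_{a'})}\ b_{i',a',u,v}^{\,p^\mu}\Bigr)_{u,v}\in M_n(\FF[b]).
\]
The corresponding terms of $E^\sigma$ have valuation $s\omega_j-j/e_F-c$.

Define $s_j$ by $s_j(\omega_{j+1}-\omega_j)=1/e_F$, and take $j$ large. By strict convexity, the least of these valuations for $s=s_j$ is attained exactly at the indices $j$ and $j+1$. It equals $\log_ps_j+O(1)$, which tends to $-\infty$. So the terms of lower degree in $z_{\sigma,i}$ are negligible, and
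\[
w^{(s_j)}(z_{\sigma,i})=i\log_ps_j+O(1).
\]
Up to a unit of $\FF[\varpi^{\pm1}]$, the symbol of $z_{\sigma,i}$ is the non-zero element $\mathrm c_i(y_{\sigma,j}+\lambda y_{\sigma,j+1})$. Here $\lambda$ is an element of $\FF^\times$ times a non-zero power of $\varpi$.

Now fix $a$ so large that the right side of \eqref{small} exceeds $w^{(s_j)}(z_{\sigma,i})$ for all large $j$. Then $\mathrm c_i(y_{\sigma,j}+\lambda y_{\sigma,j+1})\ee$ is the symbol of an element of $\mathcal R[1/p]$.

\smallskip\noindent\textbf{Step 3.}
Let $\operatorname{in}(\mathcal R)\subset\FF[X,Y,b]^r$ be the module of weighted initial forms of $\mathcal R$ modulo $\varpi$. It does not depend on $s$. Choose finitely many $\varrho_\iota\in\mathcal R$ whose reductions have initial forms generating it. For small $s$ these initial forms are the symbols of the $\varrho_\iota$.

Divide an element $\varrho\in\mathcal R$ by the $\varrho_\iota$ modulo $\varpi$, and lift the quotients coefficientwise by Teichm\"uller representatives. This gives $\varrho=\sum\lambda_\iota\varrho_\iota+\varpi\varrho'$ with $w^{(s)}(\lambda_\iota\varrho_\iota)\ge w^{(s)}(\varrho)$. Since $M$ has no $\varpi$-torsion, $\varrho'\in\mathcal R$, and we can iterate. Hence, for small $s$, the symbols of all elements of $\mathcal R[1/p]$ lie in $\operatorname{in}(\mathcal R)[\varpi^{\pm1}]$.

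So for all large $j$, every coefficient of $\mathrm c_i(y_{\sigma,j}+\lambda y_{\sigma,j+1})$, as a polynomial in $\lambda$, kills $\gr(M/\varpi)$. It therefore kills the quotient $\gr\overline M$.

\smallskip\noindent\textbf{Step 4.}
The dimension of $\overline M$ is that of the support of $\gr\overline M$ in $\operatorname{Spec}\FF[b]$. Let $\kappa$ be the function field of a component of this support, so that $\dim\mathcal D$ is the dimension of the component.

The matrix $y_{\sigma,j}$ depends only on the embedding $\tau$ of residue fields induced by $\sigma$. Write $y_{\tau,j}$ for its image in $M_n(\kappa)$. Raising the entries of $y_{\tau,j}$ to the $p$-th power gives $y_{\tau^p,j+e_F}$. So Step 3 shows that $y_{\tau,j}+\lambda y_{\tau,j+1}$ is nilpotent for all $\tau$ and all $j\ge0$.

The entries of the $y_{\tau,j}$ with $j<e_F$ generate $\kappa$, and every derivation kills $y_{\tau,e_F}$. For each $\tau$, impose on $\partial\in\mathcal D$ the conditions $\partial y_{\tau,j}=0$ in the order $j=e_F-1,\dots,0$. Lemma \ref{pencil} bounds the drop in dimension at each step, so
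\[
\dim\mathcal D\le\sum_\tau\sum_{j=0}^{e_F-1}\tfrac12\bigl(n(n-1)+o(y_{\tau,j})-o(y_{\tau,j+1})\bigr).
\]
As $o(y_{\tau,0})=o(y_{\tau^p,e_F})$, this sum telescopes to $\delta$.
\end{proof}

\begin{cor}\label{flatcor}
The module $M$ is flat over $A$.
\end{cor}
\begin{proof}
The sequence $\varpi,X_1,\dots,X_t$ is regular in $R'$. Extend it to a system of parameters. This gives a power series ring $A'\supset A$ of dimension $\dim R'$ over which $R'$ is finite.

Since $M$ is free over $\Lambda$, it is Cohen--Macaulay of dimension $1+q+D$ over $A'[[H]]$. To see this, apply \cite[Corollary A.29]{GN} to the maps from both rings into $A'[[Y]][[H]]$. By miracle flatness \cite[Proposition A.30]{GN}, $M$ is flat over $A'$ as soon as
\[
\dim M/\mm_{A'}M\le1+q+D-\dim A'=\delta .
\]
Now $M/\mm_{A'}M$ has a finite filtration whose graded pieces are quotients of $\overline M$. So the inequality follows from Proposition \ref{GK}.
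\end{proof}

\section{Proof of the main results}

We first prove a converse to Lemma \ref{easy}.

\begin{pro}\label{hard}
There are $c_3$ and $C$ such that, for all $m$ and all $f\in B_{m+c_2+c_3}$,
\[
v_m(f)\ge\min_iw_{m+c_3}(f\ee_i)-C .
\]
\end{pro}
\begin{proof}
Put $\Fil^jM=\{y\in M\mid w_0(y)\ge j\}$. Choose finitely many elements of the $\Lambda$-submodule $\mm_AM$ whose symbols generate its graded module. Let $c>0$ be an upper bound for their valuations. Since $A$ commutes with $\Lambda$, division by these elements gives
\begin{equation}\label{AR}
\Fil^jM\cap\mm_AM\subset\mm_A\Fil^{j-c}M .
\end{equation}

Choose elements $y_\iota\in\Fil^{j_\iota}M$ which lift a homogeneous basis of $\gr(M/\mm_AM)$. As $M$ is compact and flat over $A$, we have $M=\prod_\iota Ay_\iota$. Let $\ell_\iota:M\to A$ be the coordinate functionals.

An element of $\Fil^jM$ is the sum of a convergent $\OO$-linear combination of the $y_\iota$ with $j_\iota\ge j$ and of an element of $\Fil^jM\cap\mm_AM$. By \eqref{AR}, $\ell_\iota(\Fil^jM)\subset\mm_A\,\ell_\iota(\Fil^{j-c}M)$ for $j>j_\iota$. By induction,
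\[
\ell_\iota(\Fil^jM)\subset\mm_A^{\lceil(j-j_\iota)/c\rceil}\qquad(j>j_\iota).
\]
On $\mm_A^u$ we have $v_m\ge up^{-m}\ord\varpi$. Take $p^{-c_3}\le\ord(\varpi)/c$, and apply the last inclusion to the monomials $Y^\gamma b^\beta\ee_i$. We find that $\ell_\iota$ extends to $M_{m+c_3}$, with
\begin{equation}\label{ell}
v_m(\ell_\iota(y))\ge w_{m+c_3}(y)-j_\iota .
\end{equation}

The ring $R$ acts faithfully on $M$ and has finite rank over $A$. So finitely many of the $A$-linear maps $f\mapsto\ell_\iota(f\ee_i)$ are jointly injective on $R$. By Cramer's rule there is a non-zero $\Delta\in A$ such that each coordinate of $\Delta f$ is a fixed $A$-linear combination of these finitely many $\ell_\iota(f\ee_i)$. These identities extend to $f\in B_{m+c_2+c_3}$ by continuity. Since $v_m(\Delta f)\le v_0(\Delta)+v_m(f)$, the proposition follows from \eqref{ell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
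The matrix of $f$ has order $h$ exactly when $\min_iw_m(f\ee_i)+hm$ is bounded below. Apply Lemma \ref{easy} and Proposition \ref{hard}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{sup}(2), $f\in I_mB_m$. Put $m'=m-c_0-c_1-c_2$. If $j+c_3>m'$, then $m-j$ is bounded and $v_j(f)\ge v_m(f)$ suffices.

Otherwise, Lemma \ref{easy} gives $w_{m'+c_0}(f\ee_i)\ge v_m(f)-1$. We have $I_m\subset I^{\kk}_{m'+c_1}$ for every weight $\kk$ in $[d,e]$. So the test maps of level $m'$ with these weights kill $f\ee_i$. By Corollary \ref{test},
\[
w_{j+c_3}(f\ee_i)\ge v_m(f)+N(m-j)-C .
\]
Proposition \ref{hard} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $f\in\HH_h(R)$ vanish on every $Z_m$. Theorem \ref{C} gives $v_j(f)\ge(N-h)m-Nj-C$ for all $m\ge j$. If $h<N$, this forces $f=0$. The second assertion is Corollary \ref{sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
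Injectivity is Theorem \ref{A}. Let $(s_m)\in J_h^{[d,e]}(R)$, with lifts $f_m\in B_m$ such that $v_m(f_m)\ge-hm-C$. Then $f_{m+1}-f_m\in I_mB_m$, and Theorem \ref{C} gives
\[
v_j(f_{m+1}-f_m)\ge-hj+(N-h)(m-j)-C\qquad(m\ge j).
\]
So the $f_m$ converge in every $B_j$. Their limit $f$ satisfies $v_j(f)\ge-hj-C$. Since ideals of $B_j$ are closed, $f\equiv f_j$ modulo $I_jB_j$.
\end{proof}

\section{Application}

We prove Theorem \ref{E}. We are in case (G), and we take $[d,e]=[0,k-2]$, so that $N=k-2$. The representation $\rho_g\otimes\varepsilon^j$ has Hodge--Tate weights $j$ and $j+l-1$. Hence $\bigcup_mZ_m$ is exactly the set of points in Theorem \ref{E}, and uniqueness follows from Theorem \ref{A}.

\subsection{Review of the Rankin--Selberg integral}
We use the following facts from \cite[\S6.1]{FO}. Note that $a_p^2$ has valuation less than $k-1$. Let $\Hol$ be the holomorphic projection, and let $\delta^\nu$ now denote the iterated Maass--Shimura operator. On nearly holomorphic cusp forms of weight $k$, character $\psi$, order $<k/2$ and $p$-power level there is a $\K$-rational functional $l_{\ff}$. It factors through $\Hol$ and satisfies $l_{\ff}\circ U_p=a_pl_{\ff}$. In level $p^\beta$ it is given by
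\[
l_{\ff}(\Phi)=\Bigl(\frac{p^{k/2-1}}{a_p}\Bigr)^{\beta-m(\ff)}\frac{\langle\ff^\rho|_k\tau_{p^\beta},\Phi\rangle_{p^\beta}}{\langle\ff^\rho|_k\tau_{p^{m(\ff)}},\ff\rangle_{p^{m(\ff)}}}.
\]

Let $x$, $g$, $l$ and $j$ be as in Theorem \ref{E}. Put $\phi=\psi\chi_g^{-1}$, where $\chi_g$ is the character of $g$. We define $l'$, $\nu$ and an Eisenstein series $E$ of weight $l'$ as follows:
\[
\begin{array}{llll}
l+2j<k:&l'=k-l-2j,&\nu=j,&a_u(E)=\sum_{c\mid u}\phi(c)c^{l'-1};\\[3pt]
l+2j\ge k:&l'=l+2j+2-k,&\nu=k-l-j-1,&a_u(E)=\sum_{c\mid u}\phi(c)(u/c)^{l'-1}.
\end{array}
\]
In both cases $k=l+l'+2\nu$. Hida's integral formula (\cite[Theorem 6.6]{Hi}, \cite[Lemma 6.5]{FO}) reads
\[
\Lambda_{p^\beta}(j+l,\ff,g^{[p]}|_l\tau_{p^\beta})=(-1)^l2^{k+1}\sqrt{-1}^{\,l-k}p^{\beta(k-l-2j-2)/2}\,\langle\ff^\rho|_k\tau_{p^\beta},g^{[p]}\delta^\nu E\rangle_{p^\beta}.
\]
Also $U_p(g^{[p]}\delta^\nu E)=U_p(g^{[p]}\delta^\nu E^{[p]})$. So the right side of \eqref{interp} equals $l_{\ff}(\Phi_x)$, where
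\[
\Phi_x=(-1)^j\Hol\bigl(g^{[p]}\,\delta^\nu E^{[p]}\bigr).
\]

\subsection{A universal Rankin--Cohen bracket}
For holomorphic forms $g_1$ and $g_2$ of weights $l$ and $l'$, with $g_1$ cuspidal, the usual formula for holomorphic projection gives
\begin{multline}\label{RC}
(-1)^\nu\Hol(g_1\,\delta^\nu g_2)=\Hol(\delta^\nu g_1\cdot g_2)\\
=\sum_{u_1,u_2}a_{u_1}(g_1)a_{u_2}(g_2)\,u_1^\nu\ {}_2F_1\Bigl(-\nu,1-l-\nu;2-k;\frac{u_1+u_2}{u_1}\Bigr)q^{u_1+u_2}.
\end{multline}
Here the hypergeometric series is the terminating one, of degree $\nu$.

Let $\rho$ be the universal deformation and $\mathrm{Fr}_\ell$ an arithmetic Frobenius. For $u$ prime to $p$ define $t_u\in R$ by
\[
\sum t_uu^{-s}=\prod_{\ell\ne p}\det(1-\ell^{-s}\rho(\mathrm{Fr}_\ell))^{-1}.
\]
Let $\boldsymbol\chi:\Z_p^\times\to R^\times$ be the character with $\boldsymbol\chi(\ell)=\det\rho(\mathrm{Fr}_\ell)$, and put $t'_u=\sum_{c\mid u}\psi(c)c^{k-2}\boldsymbol\chi(c)^{-1}$. Let $P$ be the Sen polynomial. We set
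\[
\mathcal F(z)=\sum_{i=0}^{k-2}z^i\prod_{c=0}^{i-1}\frac{P(c)}{(c+1)(c+2-k)},\qquad
\mathcal B_u=\sum_{\substack{u_1+u_2=u\\p\nmid u_1u_2}}t_{u_1}t'_{u_2}\,\mathcal F(u/u_1)\in\OO(\XX).
\]

\begin{lem}\label{bracket}
\begin{enumerate}
\item If $p^{2m}\mid u$, then $v_m(\mathcal B_u)\ge-C$, with $C$ independent of $u$.
\item For $x\in\bigcup_mZ_m$ we have $\sum_u\mathcal B_u(x)q^u=\Phi_x$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Proposition \ref{growth}, the coefficient of $z^i$ in $\mathcal F$ lies in $\HH_{2i}(R)$. On the other hand $\ord\bigl((u/u_1)^i\bigr)\ge2mi$.

(2) At $x$ we have
\[
t_u=u^ja_u(g),\qquad t'_u=\sum_{c\mid u}\phi(c)c^{k-l-2j-1},\qquad\mathcal F(z)={}_2F_1(-j,1-l-j;2-k;z).
\]
If $l+2j<k$, the assertion is \eqref{RC}.

If $l+2j\ge k$, then $t'_u=u^{1-l'}a_u(E)$ and $j=\nu+l'-1$. Euler's transformation gives
\[
{}_2F_1(-j,1-l-j;2-k;z)=(1-z)^{l'-1}\,{}_2F_1(-\nu,1-l-\nu;2-k;z).
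\]
It is valid for the integer parameter $2-k$, because it holds modulo $z^{k-1}$ by continuity and both sides are polynomials of degree $j\le k-2$. For $z=u/u_1$ we have $1-z=-u_2/u_1$. So by \eqref{RC} the series equals $(-1)^{l'-1+\nu}\Hol(g^{[p]}\delta^\nu E^{[p]})=\Phi_x$.
\end{proof}

\subsection{Construction of the $p$-adic $L$-function}
\begin{proof}[Proof of Theorem \ref{E}]
On the finite dimensional space $S_k(p^{m(\ff)},\psi)$ we can write $l_{\ff}=\sum_{u\le u_0}\lambda_ua_u(\cdot)$ with $\lambda_u\in\K$. If $x\in Z_m$, then $g$ has conductor at most $p^{2m}$ and $\chi_g$ has conductor at most $p^m$. So $\Phi_x$ has level dividing $p^{2m+c}$, for a constant $c\ge0$ depending only on $\ff$. Hence $U_p^{2m+c}\Phi_x$ has level $p^{m(\ff)}$. Put
\[
f_m=a_p^{-2m-c}\sum_{u\le u_0}\lambda_u\,\mathcal B_{p^{2m+c}u}.
\]
By Lemma \ref{bracket}(1), $v_m(f_m)\ge-2\alpha m-C$. By Lemma \ref{bracket}(2), for $x\in Z_m$,
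\[
f_m(x)=a_p^{-2m-c}\,l_{\ff}(U_p^{2m+c}\Phi_x)=l_{\ff}(\Phi_x).
\]
The right side does not depend on $m$. By Lemma \ref{sup}(2), the $f_m$ therefore define an element of $J_{2\alpha}^{[0,k-2]}(R)$. Since $2\alpha<k-2=N$, Theorem \ref{B} gives $L_{\ff}\in\HH_{2\alpha}(R)$ with $L_{\ff}(x)=l_{\ff}(\Phi_x)$ on $\bigcup_mZ_m$. This is \eqref{interp}.
\end{proof}

\begin{thebibliography}{BHHMS}
\bibitem[Am]{Am} Y.~Amice, \textit{Interpolation $p$-adique}, Bull. Soc. Math. France 92, 1964.
\bibitem[AV]{AV} Y.~Amice, J.~V\'elu, \textit{Distributions $p$-adiques associ\'ees aux s\'eries de Hecke}, Ast\'erisque 24--25, 1975.
\bibitem[AI]{AI} F.~Andreatta, A.~Iovita, \textit{Triple product $p$-adic $L$-functions associated to finite slope $p$-adic families of modular forms}, Duke Math. J. 170, 2021.
\bibitem[BC]{BC} L.~Berger, P.~Colmez, \textit{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319, 2008.
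\bibitem[BIP]{BIP} G.~B\"ockle, A.~Iyengar, V.~Pa\v sk\=unas, \textit{On local Galois deformation rings}, Forum Math. Pi 11, 2023.
\bibitem[BHHMS]{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \textit{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. 234, 2023.
\bibitem[CEG+]{CEG} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v sk\=unas, S.~W.~Shin, \textit{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4, 2016.
\bibitem[dJ]{dJ} A.~J.~de Jong, \textit{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82, 1995.
\bibitem[DPS]{DPS} G.~Dospinescu, V.~Pa\v sk\=unas, B.~Schraen, \textit{Infinitesimal characters in arithmetic families}, Selecta Math., 2025.
\bibitem[Em1]{Em06} M.~Emerton, \textit{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164, 2006.
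\bibitem[Em2]{Em11} M.~Emerton, \textit{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint, 2011.
\bibitem[EP]{EP} M.~Emerton, V.~Pa\v sk\=unas, \textit{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7, 2020.
\bibitem[FO]{FO} K.~Fukunaga, T.~Ochiai, \textit{Multi-variable admissible distributions}, arXiv:2510.24164.
\bibitem[GN]{GN} T.~Gee, J.~Newton, \textit{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21, 2022.
\bibitem[Gu]{Gu} H.~Gu, \textit{Towards a finite-slope universal Rankin--Selberg $p$-adic $L$-function}, arXiv:2512.01184.
\bibitem[HL]{HL} Z.~Hao, D.~Loeffler, \textit{$P$-adic Rankin--Selberg $L$-functions in universal deformation families and functional equations}, arXiv:2405.12611.
\bibitem[HS]{HS} E.~Hellmann, B.~Schraen, \textit{Density of potentially crystalline representations of fixed weight}, Compos. Math. 152, 2016.
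\bibitem[Hi]{Hi} H.~Hida, \textit{A $p$-adic measure attached to the zeta functions associated with two elliptic modular forms II}, Ann. Inst. Fourier 38, 1988.
\bibitem[Ki]{Ki} M.~Kisin, \textit{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21, 2008.
\bibitem[La]{La} G.~Laumon, \textit{Un analogue global du c\^one nilpotent}, Duke Math. J. 57, 1988.
\bibitem[Lo]{Lo} D.~Loeffler, \textit{$P$-adic $L$-functions in universal deformation families}, arXiv:2003.13738.
\bibitem[Pa]{Pa} L.~Pan, \textit{A note on some $p$-adic analytic Hecke actions}, arXiv:2012.11845.
\bibitem[ST]{ST} P.~Schneider, J.~Teitelbaum, \textit{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153, 2003.
\bibitem[So]{So} R.~Sorgdrager, \textit{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.
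\bibitem[Ta]{Ta} J.~Tate, \textit{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen), Springer, 1967.
\bibitem[Ur]{Ur} E.~Urban, \textit{Nearly overconvergent modular forms}, Iwasawa Theory 2012, Springer, 2014.
\bibitem[Vi]{Vi} M.~Vishik, \textit{Non-archimedean measures connected with Dirichlet series}, Mat. Sb. 99(141), 1976.
\bibitem[ZH]{ZH} J.~Zhao, Y.~Hu, \textit{Ramified tori and Gelfand--Kirillov dimension of mod $p$ representations}, arXiv:2611.04350.
\end{thebibliography}
\end{document}
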